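\documentclass[a4paper,12pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage{indentfirst}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{Prop}{Proposition}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\ex}{\mathbf{e}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Dir}{Dir}

\begin{document}

\title{\textbf{Mass bounds topology for minimizing integral $2$-cycles in arbitrary codimension}}
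\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract}: \textit{In a closed Riemannian manifold of any dimension, we prove that the genus, the total curvature and the number of singular points of an area-minimizing integral $2$-cycle are bounded in terms of its mass. The same holds for semi-calibrated cycles and for the links of three-dimensional area-minimizing cones. In particular, such cones fall into finitely many topological types once their density is bounded.}

\section{Introduction}

Surfaces of least area can be treated as maps or as currents. Compactness theorems for maps require bounds on both the area and the genus, while for currents a bound on the mass suffices. Regularity theory leads from the second point of view back to the first. For pseudo-holomorphic cycles this step was taken by Taubes \cite{Ta} and by Rivi\`ere and Tian \cite{RT}. Bellettini and Rivi\`ere \cite{BR} carried it out for the links of Special Lagrangian cones in $\C^3$, and Bellettini \cite{B} for $J$-invariant Legendrian cycles in contact $5$-manifolds. The most general result rests on the work of Almgren \cite{Alm} and is due to Chang \cite{C} and to De Lellis, Spadaro and Spolaor \cite{DSS}: area-minimizing $2$-cycles, semi-calibrated $2$-cycles and links of three-dimensional area-minimizing cones have isolated singularities.

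These theorems concern one cycle at a time. They leave open the possibility that, along a sequence of bounded mass, more and more handles and singular points appear and then vanish in the limit. The aim of this work is to exclude that possibility.

\medskip

\textbf{Setting and main result}. Let $(\M,g)$ be a smooth Riemannian manifold of dimension $2+n$. We call an integral $2$-cycle $T$ in $\M$ \textbf{minimizing} in each of the following three cases.
\begin{itemize}
\item[(a)] $T$ is area-minimizing in every ball of a given radius $r_0>0$. This holds if $T$ has least mass in its homology class.
\item[(b)] $T$ is semi-calibrated by a smooth $2$-form $\omega$ of comass at most one, that is $\langle\omega,\vec T\rangle=1$ almost everywhere.
\item[(c)] $\M$ is the round sphere and the cone over $T$ is area-minimizing.
\end{itemize}
A point of $\spt T$ is \textit{singular} if $\spt T$ is not a smooth embedded surface near it. We write $\II$ for the second fundamental form of the regular part. The \textit{genus} of $T$ is the sum of the genera of the components of the regular part.

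\begin{thm}
\label{thm:main}
Let $\M$ be closed. For every $\Lambda$ there is a constant $C$ such that every minimizing $2$-cycle $T$ of mass at most $\Lambda$ has the following properties.
\begin{itemize}
\item[(i)] There is a set $F$ of at most $C$ points which contains all singular points of $T$ and satisfies $|\II|\leq C/\dist(\cdot,F)$ on $\spt T\setminus F$.
\item[(ii)] $\int|\II|^2\,d\|T\|\leq C$.
\item[(iii)] The genus of $T$ is at most $C$.
\end{itemize}
The constant is uniform when $(g,\omega)$ varies in a $C^\infty$-compact set and $r_0$ is fixed.
\end{thm}

It was shown in \cite{BR} that a Special Lagrangian cone in $\C^3$ has finitely many singular rays. Case (c) gives a uniform statement for all the cones that can occur as singularity models of three-dimensional area-minimizing currents.

\begin{cor}
\label{cor:cones}
Given $d$ and $\Theta$, the three-dimensional area-minimizing cones in $\R^d$ of density at most $\Theta$ have a bounded number of singular rays, and the supports of their links fall into finitely many homeomorphism types.
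\end{cor}

Theorem \ref{thm:main} is a global result. For $\eps_N\to0$ fast enough, the complex curves
\be
\label{eq:example}
\{w^2=\eps_N(z^{2N+1}-2^{-2N-1})\}
\ee
in the unit ball of $\C^2$ have bounded area and genus $N$, and they converge to a double disk. Multiplicity in the limit turns out to be the only obstruction to a local bound.

\begin{thm}
\label{thm:local}
Let $\M$ be arbitrary, and let minimizing $2$-cycles $T_k$ of locally bounded mass converge to a cycle which has multiplicity one almost everywhere. Then in every relatively compact open set the genus, the total curvature and the number of singular points of $T_k$ stay bounded.
\end{thm}

For pseudo-holomorphic curves, the question whether area bounds genus was raised by Doan and Walpuski \cite{DW}. Its link with the lack of an Allard theory at higher multiplicity is pointed out in \cite{DIW}. It has recently been answered by Zhang \cite{Z}, who bounds the genus and the total curvature by an intersection argument based on the almost complex structure. His genus bound is quadratic in the area, whereas our constant is not explicit. The main novelty of theorem \ref{thm:main} thus lies in cases (a) and (c), where no almost complex structure is available. For entire area-minimizing surfaces in $\R^4$, a genus bound in terms of the density at infinity is proved in \cite{EFM} by showing that they are algebraic. In the linear theory of multiple valued functions, singular points are counted in terms of the frequency in \cite{GS}. An estimate of the form (i) is known for embedded minimal surfaces of bounded index in $3$-manifolds \cite{CKM}.

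\medskip

Our substitute for positivity of intersections is a family of functions $d_m$, where $d_m(x)$ is the smallest radius at which $m$ sheets are visible from $x$. We show, by downward induction on $m$, that $d_m$ satisfies a Harnack inequality away from boundedly many points. For $m=2$ this gives (i).

In (\ref{eq:example}) the inequality fails because $d_2$ grows at an unbounded rate. Suppose that this happens for a group of $m$ sheets of a closed cycle. We follow the group in the direction of growth. A convexity property carries the growth across every neck, and a unique continuation theorem keeps the rate unbounded at the other end. There are only finitely many necks, so we eventually return to a place already visited, with a larger value of $d_m$. This is absurd.

The analytic tools come from Almgren's theory, in the form given to it by De Lellis and Spadaro \cite{DS1,DS2,DS3}. The convexity property is a relative of Simon's three annulus lemma \cite{S}. Exact minimal surfaces are used as references also in \cite{BDF}, and height bounds related to lemma \ref{lem:limit} appear in \cite{DMS,KW}.

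\medskip

Section \ref{local} contains the local analysis. The global argument is in section \ref{proof}. The last section collects examples and questions.

\section{Thin layers}
\label{local}

\subsection{Preliminaries.}

Put $\omega=0$ in cases (a) and (c). Put $\lambda=3$ in case (c) and $\lambda=0$ otherwise. In all three cases the current $\R\times T$ minimizes
\be
\label{eq:E}
V\mapsto\int e^{\lambda t}\big(1-\langle dt\wedge\omega,\vec V\rangle\big)\,d\|V\|
\ee
under compactly supported perturbations in $\R\times\B_{r_0}(x)$, where $\B_r$ denotes a geodesic ball and $r_0$ is small. In case (a) this follows by slicing, in case (b) the functional is non-negative and vanishes on $\R\times T$, and in case (c) it is the Euclidean mass in the coordinate $t=\log|x|$. The property passes to any cycle $S$ with $\|T\|=\|S\|+\|T-S\|$. In particular it passes to the \textbf{pieces} of $T$ in an open set $U$, by which we mean the restrictions of $T$ to open and closed subsets of $\spt T\cap U$.

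We use the following known facts, see \cite{All,F,Mo}. Minimizing cycles have bounded mean curvature, so Allard's theorem applies and the mass ratios
$$\Theta_S(x,r):=e^{c_0r}\,\|S\|(\B_r(x))/\pi r^2$$
are non-decreasing for $r\leq r_0$. Sequences of locally bounded mass subconverge to minimizing cycles, as currents, as varifolds and in the sense of supports. Limits of unbounded magnifications are area-minimizing in $\R^{2+n}$. An area-minimizing $2$-cone is a sum of planes, with integer multiplicities, which meet only at the origin. Densities are therefore integers.

By \cite{C,DSS}, singular points are isolated in all three cases. It follows that
\be
\label{eq:drop}
\text{the density at a singular point exceeds the density at all nearby points.}
\ee
Indeed, near such a point the cycle is a finite sum of multiples of cycles through it, one for each component of the regular part. If one multiplicity equals the density, there is a single summand, and it is smooth by Allard's theorem.

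We fix an integer $Q$ bounding all mass ratios. Constants may depend on $Q$ and $n$. We set $\D:=\frac1{Q!}\mathbb Z$ and, for a piece $S$,
$$d^S_q(x):=\inf\{r:\ \Theta_S(x,r)\geq q-\tfrac12\}.$$
This function is lower semicontinuous. We omit $S$ when it is the whole cycle under consideration.

\medskip

To avoid repeated passages to subsequences, all limits in the index $k$ are taken along a non-principal ultrafilter, and statements about sequences are meant for all $k$ in a set of the ultrafilter. The index is often omitted, and \textit{fixed} means independent of $k$. We write $a\lesssim b$ if $a_k/b_k$ is bounded, $a\ll b$ if $a_k/b_k\to0$, and $a\asymp b$ if $a\lesssim b\lesssim a$. In the last case $a$ and $b$ have the same \textit{order}. Orders are totally ordered. A \textit{diagonal argument} is an application of the following principle: if a statement $P_j$ holds for each fixed $j$, then $P_{j(k)}$ holds for every $j(k)$ which tends to infinity slowly enough.

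\subsection{Estimates in a box.}

Let $\Omega$ be a planar disk $B_r$ or a finite covering of a planar annulus. We use coordinates $(x,y)\in\Omega\times\R^n$ and the projection $\pi(x,y)=x$. A \textbf{$\kappa$-box with $q$ sheets} consists of data $g,\omega,\lambda$ on $\{|y|<1\}$ with
$$\|g-g_{\text{eucl}}\|_{C^{10}}+\|d\omega\|_{C^{10}}+\lambda\leq\kappa$$
and of a cycle $S$, contained in $\{|y|\leq\kappa\}$, such that $\pi_\#S=q\cur\Omega$ and $\R\times S$ minimizes (\ref{eq:E}). The number $\kappa$ is always small. If a piece of $T$ lifts injectively to a covering, the lift has this minimizing property, since competitors can be pushed down. The \textit{barycenter} of $S$ is $\bar y(x):=\frac1q\langle S,\pi,x\rangle(y)$.

\medskip

\textbf{Normal coordinates}. Write $\|\cdot\|_*$ for the $C^{6,1/2}$ norm. Given a \textit{reference} $u:\Omega\to\R^n$ with $\|u\|_*\leq\kappa$, substitute $u(x)+R(x)y$ for $y$. The matrix $R$ is close to the identity and makes the components of the $\p_{y_i}$ normal to the graph of $u$ orthonormal.

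Let $\nu$ be the $2$-form dual, in the metric $g$, to the unit multiple of $\p_{x_1}\wedge\p_{x_2}$. The homotopy formula for the dilations of $y$ gives $\nu-\omega=\omega'+(\text{closed form})$, where
$$\omega'=h(x)\cdot y\;dx^1\wedge dx^2+(\text{terms of degree at least two in }y,\,dy).$$
The coefficients of $\omega'$ are $O(\kappa)$, and $h$ is the Euler--Lagrange expression of $\text{area}-\int\omega$ at $u$. We call $u$ \textit{exact} if $h=0$. The closed form does not affect minimality, so the integrand in (\ref{eq:E}) may be replaced by $e^{\lambda t}\mathcal I$, with
$$\mathcal I(\xi)=\big(|\xi|_g-\langle dt\wedge\nu,\xi\rangle\big)+\langle dt\wedge\omega',\xi\rangle .$$
If $|\xi|_g=1$, the first term is half the squared distance from $\xi$ to the horizontal unit $3$-vector. Hence, for a Euclidean unit $\xi$ at distance $\vartheta$ from the horizontal one,
\be
\label{eq:comp}
|\mathcal I-\tfrac12\vartheta^2|\leq C\kappa(\vartheta^2+|y|^2)+C|h||y|.
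\ee
The \textit{excess measure} of $S$ is $\ex(G):=\frac12\int_{\pi^{-1}(G)}\vartheta^2\,d\|S\|$, computed in the Euclidean metric, and $\dd$ denotes its upper density.

The cycle $S$ is stationary for the two-dimensional integrand induced by $\mathcal I$. On planes of slope $\pp=(\pp_1,\pp_2)$ with $|\pp|\leq1$, the value of this integrand per unit of projected area is
\be
\label{eq:f}
f=h\cdot y+\tfrac12a^{ij}(x)\,\pp_i\cdot\pp_j+f_2(x,y,\pp)+O\big((|y|+|\pp|)^3\big).
\ee
Here $f_2$ is a quadratic form in $(y,\pp)$ without terms quadratic in $\pp$. Its coefficients and $a^{ij}-\delta^{ij}$ are $O(\kappa)$ in $C^1$. The expansion can be differentiated once.

\medskip

\textbf{Comparison with graphs}. We refer to \cite{DS1,DS2} for maps with values in the space $\mathcal A_q$ of unordered $q$-tuples and for their graphs. Let $\boldsymbol\xi$ be Almgren's bi-Lipschitz embedding of $\mathcal A_q$ in a Euclidean space, and $\boldsymbol\rho$ a Lipschitz left inverse defined on that whole space. Two results of \cite[Section 3]{DS3} hold for every cycle with $\pi_\#S=q\cur{B_4}$.

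First, if $\ex(B_4)\leq E$ with $E$ small, there are $u^\sharp:B_3\to\mathcal A_q$ and sets $K$, $K'$ such that $S$ is the graph of $u^\sharp$ over $K$ and
\be
\label{eq:lip}
\mathrm{Lip}(u^\sharp)\leq CE^{1/8},\qquad|B_3\setminus K|\leq CE^{-1/4}\ex(K'),\qquad|K'|\leq CE^{3/4}.
\ee
Second, for a test function $\psi(y)$, the function $\varphi(x)=\langle S,\pi,x\rangle(\psi)$ satisfies
\be
\label{eq:BV}
|D\varphi|(G)^2\leq C\,\mathrm{Lip}(\psi)^2\,\ex(G)\,\|S\|(\pi^{-1}(G)).
\ee
If $|y|\leq E^{1/8}$ on $\spt S$, then (\ref{eq:lip}) extends to relatively compact subdomains of any $\Omega$, by a finite covering and Lipschitz extension.

Suppose $|y|\leq\eta$ on $\spt S$. Choose a subdomain $\Omega'$ such that the slice of $S-\mathrm{graph}(u^\sharp)$ over $\p\Omega'$ has mass at most $CE^{3/4}$. Most sublevel sets of a given smooth function have this property. Let $U$ be a map on $[0,L]\times\Omega'$, with $\mathrm{Lip}(U)\leq1$, which equals $u^\sharp(x)$ on the boundary. Its graph becomes a competitor for $\R\times S$ when we add an isoperimetric filling of mass $C_L(E^{3/4})^{3/2}$. We retract the competitor onto $\{|y|\leq\eta\}$ and use (\ref{eq:comp}) to get
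\be
\label{eq:compare}
L\,\ex(\Omega')\leq e^{\kappa L}\big(\tfrac12+C\kappa+C\,\mathrm{Lip}(U)^2\big)\int|DU|^2+C_L\big(E^{9/8}+\kappa\eta^2+\eta\sup|h|\big).
\ee
Since (\ref{eq:comp}) is a pointwise bound, (\ref{eq:compare}) remains true after magnifying a small disk, with the original values of $\eta$ and $h$.

\begin{lem}
\label{lem:excess}
There is $\gamma\in(0,1)$ with the following property. If, in normal coordinates over $B_1$, we have $|y|\leq\eta$ on $\spt S$ and $|h|\leq\eta$, with $\eta$ small, then
$$\ex(G)\leq C\eta^2(|G|+\eta^2)^\gamma\ \text{ for }G\subset B_{1/2},\qquad\int_{\pi^{-1}(B_{1/2})}\vartheta^3\,d\|S\|\leq C\eta^{2+\gamma}.$$
\end{lem}

\begin{proof}
\textit{Step 1}. Let $X(r)$ be the excess of $\R\times S$ over the ball of radius $r$ in the variables $(t,x)$. Deform by $y\mapsto\sigma(t,x)y$, where $\sigma=0$ in this ball and $\sigma=1$ outside the ball of radius $r+\ell$. For $\ell\geq\eta$, minimality and (\ref{eq:comp}) give
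$$X(r)\leq C\big(X(r+\ell)-X(r)\big)+C\eta^2/\ell^2 .$$
Thus $X(r)\leq\theta X(r+\ell)+C\eta^2/\ell^2$ with $\theta<1$. We iterate with $\ell_j=c\,\theta^{j/4}$ until $\ell_j$ reaches $\eta$, and then use the mass bound. The result is $\ex(B_{3/4})\leq C\eta^2$.

\textit{Step 2}. Magnify a small disk to $B_4$ and suppose that there $E=\ex(B_4)$ is small. Given $\theta>0$, choose $\Omega'=B_r$, with $2<r<3$, so that in addition $\int_{B_r\setminus B_{r-\theta}}|Du^\sharp|^2\leq C\theta E$. Take $L=1$. Interpolate between $\boldsymbol\xi(u^\sharp)$ and its mean value in the $\theta$-neighbourhood of the boundary of $[0,1]\times B_r$, and compose with $\boldsymbol\rho$. By the Sobolev--Poincar\'e inequality the resulting map has energy at most $C\theta E+C\theta^{-2}(\int|Du^\sharp|)^2$. Moreover $\int|Du^\sharp|\leq C\int\sqrt\dd+CE^{7/8}$. For $\theta$ and then $E$ small, (\ref{eq:compare}) yields
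\be
\label{eq:reverse}
\ex(B_1)\leq\tfrac1{100}\,\ex(B_4)+C\Big(\int_{B_4}\sqrt\dd\Big)^2+C\eta^2 .
\ee

\textit{Step 3}. We conclude by Gehring's argument. Let $t$ be small and at least a large multiple of $\eta^2$. If $x\in B_{2/3}$ and $\dd(x)>t$, let $r\leq C\eta/\sqrt t$ be the largest radius with $\ex(B_r(x))\geq t\pi r^2$, among the disks contained in $B_{3/4}$. On $B_{4r}(x)$ the mean of $\dd$ is at most $t$, and by (\ref{eq:reverse}) the mean of $\sqrt\dd$ is at least $c\sqrt t$. Hence, for a large constant $N$,
$$\ex(B_{20r}(x))\leq Ctr^2\leq C\,\ex\big(B_{4r}(x)\cap\{t/N<\dd\leq Nt\}\big).$$
Put $Y(t,\rho)=\ex(B_\rho\cap\{\dd>t\})$. Vitali's lemma gives
$$Y(Nt,\rho)\leq C\big(Y(t/N,\rho+C\eta/\sqrt t)-Y(Nt,\rho)\big).$$
By iteration, $Y(t,\frac12)\leq C\eta^2(\eta^2/t)^{2\gamma}$ for all small $t$ and some $\gamma\in(0,\frac12)$. Over $\{\dd\leq t\}$ we have $\ex\leq t\,dx$ and $\vartheta^2\leq2t$. The two claims follow by taking $t=\eta^2(|G|+\eta^2)^{-1/2}$ and $t=\eta$.
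\end{proof}

\begin{lem}
\label{lem:limit}
Let $S_k$ be $\kappa_k$-boxes with $q$ sheets, in normal coordinates over $\Omega$, with $|y|\leq\eta_k\to0$ on $\spt S_k$ and $|h_k|\leq\eta_k$. There is a continuous $v\in W^{1,2}_{loc}(\Omega,\mathcal A_q)$ with the following properties.
\begin{itemize}
\item[(i)] After dividing $y$ by $\eta_k$, the supports converge locally to the graph of $v$ in the Hausdorff sense, the slices converge in measure to $v(x)$, and the barycenters converge in $L^1_{loc}$ to the average of $v$.
\item[(ii)] If $(x_k,y_k)\in\spt S_k$ and $x_k\to x\in\Omega$, then
$$c\diam v(x)\leq\lim d_q(x_k,y_k)/\eta_k\leq C\diam v(x).$$
\item[(iii)] If $\kappa_k\to0$ and $\sup|h_k|\ll\eta_k$, then $v$ is $\Dir$-minimizing on compact subsets of $\Omega$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Apply (\ref{eq:lip}) with $E=C\eta_k^2$ and put $v_k=u_k^\sharp/\eta_k$. By lemma \ref{lem:excess} the energy of $v_k$ outside $K$ tends to zero. The weak limit $v$ satisfies
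$$\tfrac12\int_G|Dv|^2\leq\lim\eta_k^{-2}\ex_k(G)\leq C|G|^\gamma$$
locally, so it is H\"older continuous by Morrey's lemma. The convergence of slices and barycenters follows from (\ref{eq:lip}).

It remains to exclude that points $(x_k,\eta_ky_k)\in\spt S_k$ have $(x_k,y_k)\to(x,y)$ with $y\notin v(x)$. Choose $\psi\geq0$ equal to one on the ball of radius $2\eps$ about $y$ and vanishing near $v(x)$. Define $\varphi_k$ as in (\ref{eq:BV}), using $\psi(\cdot/\eta_k)$. Then $\varphi_k\to0$ in $L^1$ near $x$. By (\ref{eq:BV}) and lemma \ref{lem:excess}, $|D\varphi_k|(B_\rho(x_k))\leq C_\eps\rho^{1+\gamma}$ for $\rho\geq\eps\eta_k$. So the means of $\varphi_k$ on $B_{\eps\eta_k}(x_k)$ and on $B_\rho(x_k)$ differ by at most $C_\eps\rho^\gamma$. The first mean is bounded below by a positive constant, by monotonicity and because $\ex_k(B_{\eps\eta_k}(x_k))\ll\eta_k^2$. For small fixed $\rho$ this is a contradiction.

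(ii) Near $x$, the cycle $S_k$ lies within $(\diam v(x)+\eps)\eta_k$ of a horizontal plane and projects onto it with degree $q$. This gives the upper bound. For the lower bound, discard the piece of $S_k$ which corresponds to a point of $v(x)$ at distance at least $\frac12\diam v(x)$ from $\lim y_k/\eta_k$. The rest has fewer than $q$ sheets, so by monotonicity its mass ratios at small radii are less than $q-\frac12$.

(iii) Let $v'=v$ outside a compact subset of $\Omega'$, and let $N$ be a thin collar of $\p\Omega'$ on which $v'=v$. Let $v''$ be a Lipschitz approximation of $v'$ in $W^{1,2}$. Take a cut-off $\chi=\chi_1(t)\chi_2(x)$, with compact support in $(0,L)\times\Omega'$, which equals one on $[1,L-1]\times(\Omega'\setminus N)$. Apply (\ref{eq:compare}) to $U=\eta_k\,\boldsymbol\rho\big((1-\chi)\boldsymbol\xi(v_k)+\chi\boldsymbol\xi(v'')\big)$, slicing inside $N$ where $\chi_2=0$. As $k\to\infty$ and $v''\to v'$ we get
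$$L\Dir(v,\Omega'\setminus N)\leq L\Dir(v',\Omega')+CL|N|^\gamma+C(v,v').$$
Now let $|N|\to0$ and $L\to\infty$.
\end{proof}

The \textbf{width} of $S$ over $x$ is
$$w(x):=\min\{d_q(x,y):\ (x,y)\in\spt S\}.$$
However small the width is, it controls the distance from $S$ to an exact reference.

\begin{lem}
\label{lem:ref}
Let $S$ be a $\kappa$-box over $B_1$ and suppose that $w\leq W$ on $B_{3/4}$, where $0<W\leq C\kappa$. There is an exact reference $u$ on $B_{1/2}$ with
$$\|u\|_*\leq C\kappa,\qquad|y-u(x)|\leq CW\ \text{ on }\spt S,\qquad\|\bar y-u\|_{L^1}\leq CW^2 .$$
In particular $d_q\leq CW$ at all points of $\spt S$ over $B_{1/4}$.
\end{lem}

\begin{proof}
Suppose that $u$ is exact on $B_\rho$, that $\|u\|_*\leq\sqrt\kappa$, and that $S$ lies within $\eta$ of its graph there. Let $\mathcal L$ be the Jacobi operator of $u$. In normal coordinates, test stationarity with a vertical field $\psi(x)$. By (\ref{eq:f}) and lemma \ref{lem:excess}, only the terms linear in $(y,\pp)$ exceed $O(\eta^2)$. Since $\p S=0$, they can be integrated by parts. We obtain
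$$\Big|\int\bar y\cdot\mathcal L\psi\Big|\leq\ell^{-C}\eta^2\|\psi\|_{C^1}\leq\ell^{-C}\eta^2\|\mathcal L\psi\|_{L^3}\qquad\text{for }\psi\in C_c^\infty(B_{\rho-\ell}).$$
Here $\eta^c\leq\ell\leq\frac1{100}$, with $c>0$ a small constant. By duality, $\bar y$ differs from a Jacobi field by at most $\ell^{-C}\eta^2$ in $L^{3/2}(B_{\rho-\ell})$. By interior estimates on disks of radius $\ell$, this field is bounded by $C\eta$ on $B_{\rho-2\ell}$. The inverse function theorem corrects it, with quadratic error, to an exact reference $u'$ on $B_{\rho-3\ell}$. In the original coordinates,
\be
\label{eq:newton}
\|u'-u\|_*\leq\ell^{-C}\eta,\qquad|u'-u|+\ell|D(u'-u)|\leq C\eta,\qquad\|\bar y-u'\|_{L^1}\leq\ell^{-C}\eta^2 .
\ee

Take $\ell=\eta^c$. If $\eta$ and $W/\eta$ are small enough, then $S$ lies within $\eta/2$ of the graph of $u'$ over $B_{\rho-4\ell}$. Otherwise, apply lemma \ref{lem:limit} to a sequence of counterexamples, on disks of radius $\ell$ rescaled to unit size. By (ii) the limit is $q$ times a single-valued map. By (i) and (\ref{eq:newton}), that map is the uniform limit of $(u'-u)/\eta$, written in normal coordinates. The Hausdorff convergence in (i) gives a contradiction.

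Start from the exact reference with zero boundary values and $\eta=C\kappa$. Halve $\eta$ in this way until $\eta\leq CW$. The losses of radius and the increments of $\|u\|_*$ are bounded by geometric series with small sums. One more application of (\ref{eq:newton}), with $\ell=\frac1{100}$, gives the required reference. The bound $\|u\|_*\leq C\kappa$ follows from $|u|\leq C\kappa$ and Schauder estimates.
\end{proof}

By the last inequality of the lemma and elliptic estimates, the references on overlapping disks differ by $O(W^2)$ in the norm $\|\cdot\|_*$. A partition of unity therefore yields a \textbf{glued reference} on any compact part of $\Omega$. In its normal coordinates,
\be
\label{eq:glued}
|y|\leq CW\ \text{ on }\spt S,\qquad\|h\|_{C^1}+\|\bar y\|_{L^1}\leq CW^2,
\ee
where $W$ now bounds the width on a neighbourhood of the region considered.

\subsection{Unique continuation.}

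On the $b$-fold covering of the punctured plane, with $b\leq Q$, we use the angle $\theta$ and the coordinate $s$ defined by $|x|=e^{\sigma s}$. The sign $\sigma=-1$ corresponds to a puncture and $\sigma=1$ to an end at infinity.

\begin{Prop}
\label{Prop:uc}
For $0<\eps<\gamma$ there is $\kappa_0>0$ with the following property. Let $S_k$ be cycles with $q$ sheets over $\{0<s<L_k\}$, where $L_k\to\infty$. Let $w_k(s)$ be the supremum of $w(x)/|x|$ on the circle with coordinate $s$, and let $0<W_k\leq1$. Assume that on each fixed compact interval in $[1,\infty)$:
\begin{itemize}
\item[(i)] the part of $S_k$ over $B_{|x|/2}(x)$, rescaled to unit size, is a $\kappa_0e^{-\eps s}$-box;
\item[(ii)] $w_k(s)\leq C_NW_ke^{-Ns}$ for each $N$, with $C_N$ independent of the interval.
\end{itemize}
Then there is $s_1$ such that $\sup w_k\ll W_k$ on each fixed compact interval in $[s_1,\infty)$. If $W_k\to0$, one can take $s_1=4$.
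\end{Prop}

\begin{proof}
Fix a large $N_0$ and then a large $\tau_0$. For $\tau\geq\tau_0$ put
$$\psi_\tau(s)=e^{-s}\min\big\{\tau_0^{-1/2},\,\max\{\tau^{-1/2},4-s\}\big\}^{N_0},\qquad s_\tau=4-2\tau^{-1/2}.$$
Assume for the moment that $w_k\leq\psi_\tau$ on fixed intervals. We will prove that, on each fixed compact interval in $[s_\tau,\infty)$,
\be
\label{eq:schwarz}
w_k(s)\leq\tau^Ce^{-\tau(s-s_\tau)/4}\sup_{[s_\tau,s_\tau+1]}w_k+o(W_k).
\ee
The constants $C$ in this proof do not depend on $N_0$, $\tau_0$ or $\tau$.

\textit{Step 1: a reference}. Fix $L$, and measure lengths near $x$ in units of $|x|$. Around a point with $s_\tau\leq s\leq L$, apply lemma \ref{lem:ref} successively on disks whose dyadic radii $\ell$ decrease from $\frac14$ to about $1/\tau$. Each reference shows that the next disk carries a box, after a vertical translation. Consecutive references differ in $\|\cdot\|_*$ by at most $C\ell^{-7}e^{-s}\min\{\tau_0^{-1/2},4\sqrt\ell\}^{N_0}$. Summing, all of them have $\|u\|_*\leq C\kappa$, where $\kappa=\kappa(s):=\kappa_0e^{-\eps s}$.

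Glue the references of radius about $1/\tau$. Let $\hat w(s)$ be the supremum of $w_k$ within distance $C/\tau$ of $s$. As in (\ref{eq:glued}), we get $|y|\leq C\hat w$ and $|h|+|Dh|\leq\tau^C\hat w^2$ in these units. Lemma \ref{lem:excess} applies on the disks of radius $1/\tau$.

\textit{Step 2: a Carleman inequality}. We return to the unscaled variable $y$ and write (\ref{eq:f}) in the conformal coordinates $(s,\theta)$. Integrals are now taken over the part of $S_k$ with slope at most one, with respect to the form $ds\wedge d\theta$, suitably oriented. Put
$$\pp_N=a^{sj}\pp_j,\quad H=a^{ss}|y|^2,\quad P=y\cdot\pp_N,\quad E=a^{ij}\pp_i\cdot\pp_j,\quad E_N=|\pp_N|^2/a^{ss}.$$
For a compactly supported function $\chi(s)$ we have
\begin{align}
\int2\chi P+\chi'H&=\int O(\kappa)|\chi||y|^2+\dots,\label{eq:I1}\\
\int\chi E+\chi'P&=\int O(\kappa)\big(|\chi||y||\pp|+(|\chi|+|\chi'|)|y|^2\big)+\dots,\label{eq:I2}\\
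\int\chi'(2E_N-E)&=\int O(\kappa)\big(|\chi|(|\pp|^2+|y|^2)+|\chi'|(|y||\pp|+|y|^2)\big)+\dots.\label{eq:I3}
\end{align}
The first identity expresses $\p S_k=0$, applied to the divergence of $\chi|y|^2a^{sj}\p_j$. The other two are the first variations along $\chi\,y\cdot\p_y$ and $\chi\,a^{sj}\p_j/a^{ss}$. The dots stand for the contributions of $h$, of the cubic remainder in (\ref{eq:f}), and of the points of large slope. By lemma \ref{lem:excess} they are bounded by $\tau^C\int(|\chi|+|\chi'|)^\wedge\,|x|^2\hat w^{2+\gamma}ds$, where $\wedge$ again denotes a supremum within distance $C/\tau$.

Let $\phi=\tau(s+\frac1{2\eps}e^{-\eps s})$, so that $\tau/2\leq\phi'\leq\tau$ and $\phi''=\frac12\eps\tau e^{-\eps s}$. Take $\chi=\int_0^se^{2\phi}\leq e^{2\phi}/\tau$, cut off within distance $C/\tau$ of the ends of $[s_\tau,L]$. Add (\ref{eq:I3}) for $\chi$, (\ref{eq:I2}) for $\chi'$ and (\ref{eq:I1}) for $\chi''/2$. Away from the ends, the integrand on the left is
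$$e^{2\phi}\big(2E_N+4\phi'P+2\phi'^2H+\phi''H\big)\geq e^{2\phi}\phi''H,$$
because the first three terms equal $2|\pp_N+\phi'a^{ss}y|^2/a^{ss}$. The integrand on the right is at most $C\kappa e^{2\phi}(\tau^{-1}|\pp|^2+\tau|y|^2)$. By (\ref{eq:I2}) for a cut-off of $e^{2\phi-\eps s}$, we may replace $|\pp|^2$ by $C\tau^2|y|^2$ in its integral, with errors of the same kind as before. If $\kappa_0$ is small compared with $\eps$, the right side is then absorbed.

Let $X$ be the supremum of $e^{\phi-\eps s/2}|x|w_k$ on $[s_\tau,L]$. Let $X_\p$ be the supremum of $e^\phi|x|w_k$ on the part of this interval within $C/\tau$ of the ends. Since $\hat w\leq Ce^{-s}(4/\tau)^{N_0/2}$, we have shown that, away from the ends,
\be
\label{eq:carleman}
\int e^{2\phi-\eps s}|y|^2\leq\tau^CX_\p^2+\tau^C(4/\tau)^{N_0\gamma/2}X^2 .
\ee
Suppose that $X$ is attained, up to a factor $2$, at a point $x$ away from the ends. Over the disk of radius $|x|/\tau$ about $x$ we then have $|y|\leq Cw(x)$. By lemma \ref{lem:limit} (i), (ii) and a contradiction argument, the mean of $|y|^2$ over this disk is at least $c\,w(x)^2$. So the left side of (\ref{eq:carleman}) is at least $\tau^{-C}X^2$. For $N_0$ large we conclude, in all cases, that $X\leq\tau^CX_\p$. By assumption (ii), the end $s=L$ contributes an arbitrarily small multiple of $W_k$ when $L$ is large. This proves (\ref{eq:schwarz}).

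\textit{Step 3}. If $W_k\to0$, then $w_k\leq\psi_\tau$ holds on fixed intervals for every $\tau$, and we let $\tau\to\infty$ in (\ref{eq:schwarz}). In general, (ii) allows us to translate $s$ so that $w_k\leq W_k\psi_{\tau_0}$. Suppose $w_k\leq W_k\psi_\tau$. For $s\leq4-\tau^{-1/2}$ we have $\psi_{2\tau}=\psi_\tau$. For larger $s$, (\ref{eq:schwarz}) gains a factor $\tau^Ce^{-\sqrt\tau/8}$, so $w_k\leq W_k\psi_{2\tau}$ there too. By induction the bound holds for arbitrarily large $\tau$, and $\psi_\tau\to0$ on $[4,\infty)$.
\end{proof}

\subsection{Dir-minimizers on a cylinder.}

\begin{lem}
\label{lem:cyl}
Let $v$ be a non-zero $q$-valued map with zero average on the $b$-fold covering of $\R^2\setminus\{0\}$, where $bq\leq Q$. Assume that $v$ is $\Dir$-minimizing on compact sets and that $|v|\leq C(|x|^N+|x|^{-N})$ for some $N$. Then there are $\beta_-\leq\beta_+$ in $\D$ with
$$\diam v(x)=|x|^{\beta_-+o(1)}\ \text{ as }|x|\to0,\qquad\diam v(x)=|x|^{\beta_++o(1)}\ \text{ as }|x|\to\infty .$$
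If $\beta_-=\beta_+$, then $v$ is homogeneous, it has no zeros, and its graph is a disjoint union of smooth coverings of the domain.
\end{lem}

\begin{proof}
Put $s=\log|x|$. Suppose first that $v$ is homogeneous of degree $\beta$. For every continuous selection $v_1(\theta)$ of $v(0,\theta)$ on an interval, the function $e^{\beta s}v_1(\theta)$ is harmonic. Two selections that meet can be exchanged at the meeting point, so by analyticity they coincide. Thus the sheets are disjoint. Each of them closes up after at most $Q$ turns, so $\beta\in\D$. There are at least two of them, since the average is zero.

In general, let $H$, $E_s$, $E_\theta$ be the integrals of $|v|^2$, $|\p_sv|^2$, $|\p_\theta v|^2$ over the circle with coordinate $s$. The zeros of $v$ are isolated \cite[Theorem 0.12]{DS1}, so $H>0$. Outer and inner variations \cite[Chapter 3]{DS1} and the Cauchy--Schwarz inequality give
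$$H''=2(E_s+E_\theta),\qquad E_s-E_\theta=\mu\ \text{ (a constant)},\qquad H'^2\leq4HE_s .$$
Hence $\sqrt H$ is convex and $(\log H)''\geq-2\mu/H$. We claim that $H'/2H$ has limits $\beta_-\leq\beta_+$ as $s\to\mp\infty$, and that they are equal only if $v$ is homogeneous. The growth assumption makes such limits finite.

If $\mu=0$, the claim follows from the convexity of $\log H$ and the equality case of the Cauchy--Schwarz inequality. Let $\mu\neq0$. Then $H''\geq2|\mu|$, so $1/H$ is integrable, the limits exist, and $\beta_-\leq0\leq\beta_+$. We must show that they are not both zero. Put $G(L)=H(L)+H(-L)$ and let $E(L)=G'(L)/2$ be the energy on $\{|s|<L\}$. Since $\sqrt G$ is convex and unbounded, $E\geq(1-o(1))G/L$.

Build a competitor on $\{|s|<L\}$ as follows. In collars of width one, interpolate to the constants $v_\pm=v(\pm L,0)$, at a cost $CE'(L)$. Then join $v_-$ to $v_+$ by segments. Because the averages vanish, the mean over all matchings of the sum of squared distances is $|v_-|^2+|v_+|^2$, and we choose a matching which does at least as well. For large $L$ this gives
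$$E\leq\tfrac23\,G/L+CE'\leq\tfrac34\,E+CE'.$$
So $E$, and with it $G$, grows exponentially. The claim is proved.

Finally let $s_j\to\pm\infty$. By compactness of $\Dir$-minimizers \cite[Proposition 3.20]{DS1}, the maps $v(s_j+\cdot,\cdot)/\sqrt{H(s_j)}$ subconverge locally uniformly to a local minimizer with $H=e^{2\beta_\pm s}$. This limit has $\mu=0$, so it is homogeneous. The first paragraph gives the remaining assertions.
\end{proof}

\section{Proof of theorems \ref{thm:main} and \ref{thm:local}}
\label{proof}

Both theorems are proved by contradiction. We may thus consider minimizing cycles $T_k$, for smoothly convergent data, which converge to a cycle $T$ such that
\be
\label{eq:compact}
\text{the set where $T$ has density at least $2$ is compact.}
\ee
In theorem \ref{thm:local} this is achieved by replacing $\M$ with a relatively compact open set whose boundary avoids the singular points of $T$. All points below stay in a fixed compact neighbourhood of the set (\ref{eq:compact}), which is $\M$ itself in theorem \ref{thm:main}. We assign multiplicity one to each component of the regular part of $T_k$. This produces a minimizing cycle with the same support, and now $d_2>0$ off a discrete set.

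\subsection{Collisions}

A \textit{point} now means a sequence of points, and a \textit{finite set} $F$ is a finite non-empty set of such sequences. A \textbf{scale} is a pair $(p,r)$ of sequences, with $0<r\leq r_0$. We identify $(p,r)$ and $(p',r')$ if $r\asymp r'$ and $|p-p'|\lesssim r$, where $|p-p'|$ denotes the distance. Magnifying about $p$ by $1/r$, we obtain limits $\M_\infty$, $T_\infty$, $F_\infty$ of $\M$, $T_k$, $F$. Here $\M_\infty=\M$ if $r\asymp1$, and $\M_\infty=\R^{2+n}$ if $r\ll1$. The functions $d_q$ are always measured in the original units.

Let $\Sigma$ be a connected surface immersed in $\M_\infty$. A \textbf{layer} $S$ of size $q$ over $\Sigma$ assigns to each small disk in $\Sigma$ a piece of $T_k$ which converges to $q$ times that disk. The pieces must agree over overlapping disks and be disjoint over disjoint ones. For compact $K\subset\Sigma$, let $\eta_S(K)\ll r$ be the supremum of $d_q^S$ over $K$. The layer is \textbf{tame} if $\eta_S(K)$ has the same order $\eta_S$ for all $K$ with non-empty interior.

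Suppose that $\eta_S(K)\lesssim\eta\ll r$ for all $K$. Then (\ref{eq:glued}) and lemma \ref{lem:limit} give, locally on $\Sigma$, a \textbf{blow-up} $v$ with zero average. Its diameter is comparable to the limit of $d^S_q/\eta$. If $r\ll1$ and $\Sigma$ is a plane, or a finite covering of a punctured plane, then $v$ is globally defined and $\Dir$-minimizing on compact sets.

\begin{lem}
\label{lem:tame}
If the orders of the $\eta_S(K)$ have a maximum, then $S$ is tame.
\end{lem}

\begin{proof}
Let $\eta$ be the maximal order. The corresponding blow-up is not zero. If it vanishes near a point $z$, apply proposition \ref{Prop:uc} over the tangent plane to $\Sigma$ at $z$, with $b=1$, $\sigma=-1$ and $W_k=\eta/r\to0$. It shows that the blow-up vanishes in a disk about $z$ whose radius is locally uniform on $\Sigma$. Since $\Sigma$ is connected, the blow-up cannot vanish on an open set.
\end{proof}

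A \textbf{collision} of size $q\geq2$ is a triple $(x,r,S)$, where $S$ is a piece of $T_k$ in $\B_r(x)$ whose limit at the scale $(x,r)$ has density $q$ at the center, and
$$\inf_{\spt S\cap\B_{\eps r}(x)}d_q^S\ \ll\sup_{\spt S\cap\B_{\eps r}(x)}d_q^S\qquad\text{for every small fixed }\eps>0.$$
Only the germ of $S$ at the center matters, so we may move $x$ by $o(r)$ and multiply $r$ by a small constant. Suppose a piece with density $q$ at the center is not a collision. Then $d^S_q\ll r$ near the center, so the limit is smooth there by (\ref{eq:drop}), and $S$ is a layer whose blow-up has no zeros near the center. We shall prove the following statement for all $m\geq1$.

\medskip

$P(m)$: \textit{there is a finite set $F$ such that every collision $(x,r,S)$ of size greater than $m$ has $\dist(x,F)\ll r$.}

\medskip

$P(Q)$ is trivial. \textit{Until the end of section \ref{step} we assume $P(m)$ for some $m\geq2$.} The set $F$ can be enlarged at will.

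\medskip

\textbf{The tree of pieces}. Fix a scale $(p,r)$ and $z\in\spt T_\infty\setminus F_\infty$. The \textit{size} of a piece near $z$ is the density of its limit at $z$. We build a finite tree of such pieces, whose root is all of $T_k$ near $z$. A node $S$ of size $q>m$ is not a collision, so it is a layer with $d_q^S\asymp\eta_S$ at all points near $z$. Its blow-up has at least two distinct values at $z$. By lemma \ref{lem:limit} these values split $S$ into smaller layers, its \textit{children}, at mutual distances of order $\eta_S$. Nodes of size at most $m$ are \textit{leaves}.

Call a node $S'$ of size $j$ \textit{thin} if $d_j^{S'}\ll\eta_S$ on a whole neighbourhood of $z$, where $S$ is its parent. For the root, read $r$ in place of $\eta_S$. This inequality always holds at points converging to $z$. Hence nodes of size greater than $m$ are thin, and every node is at distance $\gtrsim\eta_S$ from the rest of $T_k$. A leaf of size $m$ which is not thin is either a root with singular limit or, by lemma \ref{lem:tame}, a tame layer near $z$ with order $\eta_S$. In neither case does it contain thin nodes of size $m$ at nearby points.

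Consequently the thin nodes of size at least $m$ are locally constant in $z$. They fit together into layers over finite coverings of smooth connected components of $\spt T_\infty\setminus F_\infty$. We call these the \textbf{main layers}. Over compact subsets of $\M_\infty\setminus F_\infty$, a main layer $S$ of size $q$ is open and closed in $\spt T_k$, and $d_q^S=d_q$ on it. Main layers of size greater than $m$ are tame.

\begin{lem}
\label{lem:leaf}
\begin{itemize}
\item[(i)] Let $(x,r',S')$ be a collision of size $m$ with $r'\lesssim r$, where $x$ converges to $z\notin F_\infty$ at the scale $(p,r)$. Then the germ of $S'$ agrees with a leaf at $z$, and this leaf is a collision of size $m$.
\item[(ii)] A layer of size $m$ which avoids $F_\infty$ and is not tame is part of a main layer.
\end{itemize}
\end{lem}

\begin{proof}
Let $S$ be the smallest node which contains the germ of $S'$. Its size is at least $m$, by monotonicity. Suppose it is not a leaf. Then $S'$ meets two children of $S$ in every ball $\B_{\eps r'}(x)$, so $\eta_S\ll r'$. Now $S'$ lies within $C\eta_S$ of a reference graph. It splits into layers of size less than $m$, at mutual distances $\gtrsim\eta_S$. Hence $d_m^{S'}\asymp\eta_S$ near the center, and $S'$ is not a collision. So $S$ is a leaf of size $m$, and it agrees with the germ of $S'$. If $S$ were not a collision, neither would $S'$ be.

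For (ii), the same argument shows that near each point the layer is either tame or a thin leaf. If it is tame near all points, it is tame. Otherwise it agrees with a main layer somewhere, hence everywhere by connectedness.
\end{proof}

\subsection{Following the growth}

The next proposition is the core of the proof.

\begin{Prop}
\label{Prop:tame}
At every scale centered at a point of $F$, all main layers of size $m$ are tame. At all but finitely many of these scales, $T_\infty$ is a cone, $F_\infty=\{0\}$, and the main layers of size at least $m$ have homogeneous blow-ups.
\end{Prop}

\begin{proof}
Since $P(m)$ implies $P(q)$ for $q>m$, we may assume by downward induction that the proposition holds for all larger sizes.

\medskip

\textit{Step 1: necks and strands}. Call a scale $(p,r)$ with $p\in F$ a \textit{vertex} if $r\asymp1$, or $F_\infty\neq\{0\}$, or $T_\infty$ is not a cone, or some main layer of size greater than $m$ has a non-homogeneous blow-up. There are finitely many vertices. Indeed, in the second case $r\asymp|p-p'|$ for some $p'\in F$, and in the third case $r\asymp d_j(p)$ for some $j\leq Q$.

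For each $p$, the vertices cut the integers $i\leq\log r_0$ into finitely many intervals, the \textit{necks}. One of them is unbounded below. A position $i$ in a neck is \textit{deep} if its distance from the ends tends to infinity. Then $(p,e^i)$ is not a vertex.

Put $A_i=\{e^{i-1}<|x-p|<e^{i+1}\}$, and divide the mass of a piece in $A_i$ or in $A_i\cap A_{i+1}$ by the area of the corresponding flat annulus. At deep positions this ratio tends to an integer, the \textit{weight} of the piece. The weight of a piece in $A_i$ equals that of its restriction to $A_i\cap A_{i\pm1}$. By a diagonal argument, weights are defined and have this property along the whole neck, once we shorten it by a fixed amount.

The components of positive weight of the sets $\spt T_k\cap A_i$, joined through their intersections, thus carry an integer flow of total at most $Q$. We decompose it into at most $Q$ paths $(Z_i)$, the \textbf{strands}. By monotonicity, each point of $\spt T_k$ with $|\log|x-p|-i|\leq\frac12$ lies in $Z_i$ for some strand. Along a strand put
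$$\Phi(i):=\log\,\sup_{Z_i}\,\min\{d_m,e^i\}.$$

At a deep position all leaves are layers over finite coverings of punctured planes. Within bounded distance of that position, a strand stays in one leaf. There are two cases.
\begin{itemize}
\item[(A)] The leaf has size less than $m$. The parent has a homogeneous blow-up of some degree $\beta\in\D$, and on the leaf $d_m$ is comparable to the distance between the children of the parent. Hence $\lim_k(\Phi(i+j)-\Phi(i))=\beta j+O(1)$, uniformly in fixed $j$. If the leaf is a root, the same holds with $\beta=1$.
\item[(B)] The leaf is a main layer of size $m$. Each $Z_{i+j}$ meets all its fibers over compact parts of the corresponding annulus. By lemma \ref{lem:ref}, $e^\Phi$ controls $d_m$ on the whole layer.
\end{itemize}
This gives the following \textbf{convexity property}.
\be
\label{eq:convex}
\begin{array}{c}
\text{For fixed $\tau\notin\D$, the maximum of $\Phi(i)-\tau i$ on a finite interval of a neck}\\
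\text{is attained only within bounded distance of its endpoints.}
\end{array}
\ee
Otherwise a maximum occurs at a deep position, far from both endpoints. In case (A) this forces $\tau=\beta$. In case (B) we get a non-zero blow-up with $\diam v\leq C|x|^\tau$, so that $\beta_+\leq\tau\leq\beta_-$ in lemma \ref{lem:cyl}. Both conclusions contradict $\tau\notin\D$.

\medskip

\textit{Step 2: departure}. Let $S$ be a main layer of size $m$ which is not tame, at any scale centered in $F$. We claim that
\be
\label{eq:claim}
\begin{array}{c}
\text{at some vertex there are a main layer $S'$ of size $m$, not tame,}\\
\text{and a compact set $K'$, with $\eta_S(K)\ll\eta_{S'}(K')$ for all $K$.}
\end{array}
\ee
By lemma \ref{lem:tame} the orders $\eta_S(K)$ have no maximum. By (\ref{eq:compact}), the layer can leave compact sets only towards $F_\infty$ or, if $r\ll1$, towards infinity. In both cases it is eventually covered by finitely many strands. Along one of them, in one direction, the values $e^\Phi$ exceed in order every $\eta_S(K)$.

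Renumber the positions on this strand as $j=0,1,\dots,J$, from our scale to the end of the neck. For each fixed $j$ there is a fixed $j'>j$ with $\Phi(j')-\Phi(j)\to+\infty$. So the maximum of $\Phi(j)-\tau j$ on $[0,J']$, where $J'\to\infty$, is never attained at bounded $j$. By (\ref{eq:convex}),
\be
\label{eq:steep}
\text{for all }\tau\notin\D\text{ this maximum is attained within bounded distance of }J'.
\ee
In particular case (A) does not occur at any position far from both $0$ and $J$. Also $J$ is finite, since $\Phi$ tends to $-\infty$ at the unbounded end of a neck. The strand therefore arrives at a vertex.

Let $l=J-j$ be the distance from that vertex and $r(l)$ the corresponding radius. Write $Z(l)$ for the strand and $\hat w(l)=e^{\Phi}/r(l)$. For fixed $l_0$ let $W(l_0)=\max_{l_0\leq l\leq J}\hat w(l)\leq1$. By (\ref{eq:steep}), this maximum is attained at a bounded $l$, at which $e^\Phi\gg\eta_S(K)$ for all $K$. Moreover
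\be
\label{eq:decay}
\hat w(l)\leq C_{N,l_0}\,W(l_0)\,e^{-Nl}\qquad\text{for all }N\text{ and }l_0\leq l\leq J.
\ee

\textit{Step 3: coordinates at the arrival}. We work in normal coordinates of $g$ centered at $p$. By (B) and a diagonal argument, the following holds for all large fixed $l$. The set $Z(l)$ lies in a narrow cone about a plane through $p$. It is contained in a piece which lifts to a cycle with $m$ sheets over a covering of an annulus in that plane. This piece contains $\spt T_k\cap\B_{2d_m(x)}(x)$ for each of its points $x$.

Over a disk, two $m$-sheeted pieces of this kind which share a point coincide, because their intersection has mass ratio at least $m-\frac12$ at some small radius. So these pieces join into a single band with $m$ sheets over a $b$-fold covering, where $b\leq Q$.

Let $\delta(l)$ be the minimum of $\sup_{Z(l)}\dist(\cdot,\Pi)/r(l)$ over planes $\Pi$ through $p$. We claim that, for some fixed $L$ and all fixed $l\geq2L$,
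\be
\label{eq:flat}
\delta(l)\leq\max_{|l'-l|\leq L}\Big(\tfrac14\delta(l')+L\hat w(l')+Lr(l')\Big).
\ee
Otherwise a diagonal argument gives a deep position $l$ such that $\delta(l')\leq4\delta(l)$ and $\hat w(l')+r(l')\ll\delta(l)$ whenever $|l'-l|$ is bounded. The optimal planes at $l$ and $l'$ differ by at most $C|l'-l|\delta(l)$. Apply lemma \ref{lem:limit} with the plane at $l$ as reference, dividing heights by $\delta(l)$. The limit is $m$ times a harmonic function on the $b$-fold covering of the punctured plane, bounded by $C|x|(1+|\log|x||)$. By Fourier expansion it is linear. Tilting the plane accordingly contradicts the definition of $\delta(l)$.

As $k\to\infty$, the limits of $\hat w(l)$ and $r(l)$ are $O(e^{-l})$. For $r(l)$, note that either the vertex has $r\ll1$ or the neck lies below it. By (\ref{eq:flat}), $\lim_k\delta(l)$ decays exponentially, and so do the differences of consecutive optimal planes. Hence, from some fixed $l$ on, the band satisfies assumption (i) of proposition \ref{Prop:uc} over a fixed plane, for some $\eps>0$. Assumption (ii) follows from (\ref{eq:decay}).

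\medskip

\textit{Step 4: tameness}. Proposition \ref{Prop:uc} and lemma \ref{lem:ref} show that, for every fixed $l_0$, we have $\hat w(l)\ll W(l_0)$ for all large fixed $l$. In particular $\hat w(l)\to0$ for all fixed $l$ beyond some $l_1$. There the band converges to $m$ times a smooth surface, so it is a layer at the vertex. Taking $l_0>l_1+2$, we see that this layer is not tame. By lemma \ref{lem:leaf} it is part of a main layer $S'$. This proves (\ref{eq:claim}).

There are only finitely many non-tame main layers of size $m$ at vertices, since each contains an end of a strand. The relation (\ref{eq:claim}) between them is transitive and irreflexive. So it cannot assign a successor to each of them unless there are none. By (\ref{eq:claim}) again, there are none at any scale centered in $F$.

\medskip

\textit{Step 5: homogeneity}. The increments $|\Phi(i+1)-\Phi(i)|$ are now bounded at every deep position. By a diagonal argument one bound $N$ serves for all deep positions. So lemma \ref{lem:cyl} applies in case (B), and in both cases
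$$\lim_k\big(\Phi(i+j)-\Phi(i)\big)=\beta_\pm(i)\,j+o(|j|)\qquad\text{as }j\to\pm\infty,$$
with $\beta_-(i)\leq\beta_+(i)$ in $\D\cap[-N,N]$. The inequality is strict if the strand lies in a main layer of size $m$ with non-homogeneous blow-up. If $i,i'$ are deep and $i'-i\to+\infty$, then $\beta_+(i)\leq\beta_-(i')$. Otherwise a value of $\tau$ between these numbers would violate (\ref{eq:convex}) on $[i,i']$. Each strand therefore meets at most $2NQ!$ non-homogeneous blow-ups, and there are finitely many strands.
\end{proof}

We may add any point to $F$. Together with lemma \ref{lem:leaf}, this shows that \textit{at every scale, all layers of size $m$ which avoid $F_\infty$ are tame}. Indeed, near any given point of the layer we can center the scale at a different point.

\subsection{The inductive step}
\label{step}

\begin{lem}
\label{lem:finite}
The scales centered at points of $F$ carry, in total, finitely many collisions of size $m$ away from $F_\infty$.
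\end{lem}

\begin{proof}
By lemma \ref{lem:leaf} such a collision is a leaf. At the non-exceptional scales of proposition \ref{Prop:tame}, the leaves of size $m$ have blow-ups without zeros, so there are no collisions. Suppose that one of the remaining scales $(p,r)$ carries infinitely many collisions $S^j$. Their centers $z_j$ may be taken distinct. They accumulate at infinity or at a point $z$, and in the latter case we enlarge $F$ so that $z\in F_\infty$. Let $R_j$ be $|z_j|$ or $|z_j-z|$ respectively.

Choose $\eps_j\leq R_j/j$ so that the limit of $S^j$ has mass ratio less than $m+1/j$ in $\B_{\eps_j}(z_j)$. For each fixed $j$, the infimum of $d_m^{S^j}$ on $\B_{\eps_j/j}(z_j)$ is less than $1/j$ times the supremum. A diagonal argument therefore gives a collision of size $m$ and radius $\eps_jr$, where $j=j(k)\to\infty$. By lemma \ref{lem:leaf} there is a collision away from $F_\infty$ at a scale of radius $R_jr$ centered in $F$. If $j(k)$ grows slowly enough, this scale is not exceptional, which is a contradiction.
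\end{proof}

Adding the centers of these collisions to $F$ creates new scales, and these may carry new collisions. The process ends if the centers are well chosen.

\begin{Prop}
\label{Prop:step}
$P(m)$ implies $P(m-1)$.
\end{Prop}

\begin{proof}
All collisions $(x,r,S)$ in this proof have size $m$ and $r\lesssim\dist(x,F)$. Say that $(x',r',S')$ lies \textit{below} $(x,r,S)$ if $r'\lesssim r$, $|x'-x|\ll r$, and the germ of $S'$ agrees with $S$. Call a collision \textit{resolvable} if there is a finite set $F'$ such that every collision $(x',r',S')$ below it has $\dist(x',F')\ll r'$. By lemmas \ref{lem:leaf} and \ref{lem:finite}, every collision lies below one of finitely many. So it suffices to show that every collision is resolvable.

\medskip

\textit{Step 1: successors}. Let $(x,r,S)$ be a collision. By lemma \ref{lem:finite} it is the only one in $S\cap\B_{2\eps r}(x)$ at its scale, for small $\eps$. Let $p$ minimize $d_m^S$ on $\spt S\cap\overline\B_{\eps r}(x)$. Either the limit of $S$ is singular at the center and (\ref{eq:drop}) applies, or $S$ is a tame layer whose blow-up vanishes only at the center. In both cases $|p-x|\ll r$.

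Let $(x',r',S')$ lie below $(x,r,S)$, with $r'\lesssim R:=|x'-p|$. Apply lemma \ref{lem:leaf} with $F\cup\{p\}$. It shows that $(x',r',S')$ lies below a collision at the scale $(p,R)$, away from the origin. By monotonicity the piece of that collision is again $S$. We call the collisions of $S$ obtained in this way the \textit{successors} of $(x,r,S)$. There are finitely many, by lemma \ref{lem:finite}. A collision is resolvable if all its successors are. So we only have to exclude an infinite chain of successors.

\medskip

\textit{Step 2: the rank}. Consider a successor at the scale $(p,R)$, with center $z\neq0$. By the choice of $p$ we have $d^S_m(p)\ll R$. The limit of $S$ at this scale is therefore a cone of density $m$. It has density $m$ at $z$ too, so it is $m$ times a plane. Thus $S$ is a tame layer over that plane, with a non-zero $\Dir$-minimizing blow-up $v$. This map vanishes at $z$. By the choice of $p$, it also vanishes at $0$.

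Define the \textit{rank} of the successor as the order of vanishing of $v$ at $z$. By the monotonicity of Almgren's frequency \cite[Chapter 3]{DS1}, the rank is the degree of a homogeneous tangent map. It is therefore a positive element of $\D$.

\medskip

\textit{Step 3: the rank decreases}. Let a successor have radius $R$ and rank $\alpha$, and let $p'$ be the point chosen for it in step 1. Let one of its own successors occur at the scale $(p',R')$, with blow-up $v'$. Fix $\tau$ with $\alpha<\tau<\alpha+1/Q!$ and a small $\eps$. Choose $\rho\in[R',\eps R]$ which maximizes, up to a factor $2$, the quantity
$$\rho^{-\tau}\sup\{d_m^S(x):\ x\in\spt S\cap\B_\rho(p')\}.$$
We cannot have $\rho\asymp R$, because $\tau>\alpha$. Suppose $R'\ll\rho\ll R$. The limit of $S$ at the scale $(p',\rho)$ is a cone of density $m$. If it is not a plane, the supremum is comparable to the radius at all comparable radii, which forces $\tau=1$. If it is a plane, we get a non-zero blow-up with diameter at most $C|x|^\tau$, which forces $\tau\in\D$ by lemma \ref{lem:cyl}. Both are impossible.

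Hence $\rho\asymp R'$, and $|v'|\leq C|x|^\tau$ for large $|x|$. Apply lemma \ref{lem:cyl} to $v'$, with the origin placed at the center of the new successor. Then $\beta_+\leq\alpha$, and $\beta_-$ is the new rank. Since $v'$ has a second zero, $\beta_-<\beta_+$. The rank has dropped by at least $1/Q!$, so every chain of successors is finite.
\end{proof}

\subsection{Conclusion}

By proposition \ref{Prop:step}, $P(1)$ holds with some finite set $F$. Take any point $x\in\spt T_k\setminus F$. Consider the scale centered at the nearest point of $F$, with radius comparable to $\dist(x,F)$. All leaves have size one, so by Allard's theorem they converge smoothly after rescaling. Since the sequence $x$ was arbitrary, $T_k$ is regular off $F$ and
$$|\II|\leq C/\dist(\cdot,F).$$

Cut $\spt T_k$ into necks as in the proof of proposition \ref{Prop:tame}, using only the first three kinds of vertices. At deep positions the sheets converge smoothly to planes through the center. After shortening the necks by a fixed amount, the spheres about the center are therefore uniformly transversal to $T_k$. Each neck is then a union of at most $Q$ annuli, and each spherical slice has bounded total geodesic curvature. By the Gauss--Bonnet formula, the integral of the Gauss curvature $K$ between any two slices is bounded. The Gauss equation gives $|\II|^2\leq C-2K$, so $\int|\II|^2$ is bounded on the necks. The rest of $\spt T_k$ lies in boundedly many regions, one for each vertex $(p,r)$, of area $O(r^2)$, on which $|\II|\leq C/r$. Hence $\int|\II|^2\leq C$. Restoring the multiplicities, which are at most $Q$, changes only the constant.

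Finally, remove from $\spt T_k$ very small balls about the points of $F$. In the setting of theorem \ref{thm:local}, also cut along a fixed hypersurface transversal to $T$ in the region of smooth convergence. We obtain a compact surface with boundedly many boundary curves and, by monotonicity, boundedly many components. By the Gauss--Bonnet formula its Euler characteristic is bounded, and hence so is its genus. Thus no sequence violates theorem \ref{thm:main} or theorem \ref{thm:local}, and both are proved.

In corollary \ref{cor:cones}, the mass of the link is $4\pi$ times the density of the cone. Its support is obtained from a closed oriented surface, with bounded genus and boundedly many components, by identifying boundedly many points. This leaves finitely many homeomorphism types. \qed

\section{Final remarks}
\label{ex}

\textbf{Examples}. We list some situations covered by theorem \ref{thm:main}, and one that is not.

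\medskip

$\bullet$ Fix a class in $H_2(\M,\mathbb Z)$ and a compact family of metrics on the closed manifold $\M$. The mass-minimizing cycles in that class, for all metrics of the family, have bounded genus. In particular, handles cannot accumulate along a path of metrics, even when the minimizers converge to a multiple of a singular surface.

\medskip

$\bullet$ The density of a three-dimensional area-minimizing current is bounded on compact sets away from its boundary. By corollary \ref{cor:cones}, the tangent cones at all points of such a set have finitely many topological types. This applies to Special Lagrangian and to associative $3$-folds.

\medskip

$\bullet$ Let $(\M^5,\alpha)$ be a closed contact manifold, with an almost complex structure $J$ on $\ker\alpha$ such that $d\alpha(v,Jv)=0$. The $J$-invariant cycles of \cite{B} are semi-calibrated, as shown in section 2.3 of that paper. The number of their singular points and their genus are therefore bounded in terms of their mass.

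\medskip

$\bullet$ Minimality cannot be weakened to stationarity. Lawson's surfaces $\xi_{g,1}\subset S^3$ \cite{L} have bounded area and arbitrary genus.

\medskip

\textbf{Further questions}. Our proof gives no rate for the dependence of $C$ on $\Lambda$. Plane algebraic curves show that it is at least quadratic, and \cite{Z} shows that the genus of pseudo-holomorphic curves grows at most quadratically. We do not know whether the same is true for area-minimizing cycles. Nor do we know whether area bounds genus for closed stable minimal surfaces in higher codimension, since the competitors used in section \ref{local} change the topology.

\end{document}
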